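# Estimates for Fourier transforms of hypersurface measures in $\mathbb R^{n+1}$ and an application to maximal averages

Claude

*Autonomous unpublished manuscript*

## 1. Background and Theorem Statements.

Consider a real-analytic hypersurface in $\mathbb R^{n+1}$, $n\ge2$, with a smooth density concentrated near one of its points. A rigid motion makes this piece of the hypersurface the graph of a real-analytic function $S$ with $S(0)=0$ and $\nabla S(0)=0$. We exclude $S\equiv0$. Apart from a sign in the frequency, the Fourier transform of the measure is

$$T(\lambda,\mu)=\int_{\mathbb R^n}e^{i\lambda S(x)+i\mu\cdot x}\phi(x)\,dx, \tag{1.1}$$

where $\phi$ is smooth and supported near the origin.

Let $B_\rho$ be the ball of radius $\rho$ about the origin. Resolution of singularities [AGV] provides a rational $\epsilon>0$ and an integer $m\ge0$ such that, for every small $\rho$,

$$|\{x\in B_\rho:|S(x)|\le r\}|\approx r^\epsilon|\ln r|^m\qquad(r\to0). \tag{1.2}$$

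For $\epsilon<1$ this pair gives the sharp decay rate of $T(\lambda,0)$. The basic question is whether that rate survives linear perturbations of the phase, that is, whether

$$|T(\lambda,\mu)|\le C|\lambda|^{-\epsilon}(\ln|\lambda|)^m\qquad\text{for all }|\lambda|>2,\ \mu\in\mathbb R^n. \tag{1.3}$$

For $n=2$ the answer is yes by Karpushkin's theorem [K], and smooth phases are treated in [D], [IKeM] and [IM]. Also for $n=2$, Greenblatt [G1] gave a different proof of (1.3) when $\epsilon\le\frac13$, and he proved the estimate $|T(\lambda,\mu)|\le C|\mu|^{-1/2}\|\phi\|_{C^1}$ for every real-analytic $S$.

In more variables, Varchenko [V] showed that the decay rate is unstable under general analytic perturbations. Uniform estimates are known for special classes, including convex hypersurfaces of finite line type [BNW] and polynomials in three variables with identically vanishing Hessian determinant [IT]. For arbitrary real-analytic $S$, the best result we know of is in [G2]. It gives (1.3) when $\epsilon<\frac1{n+1}$, and that paper leaves open whether the number $\frac1{n+1}$ can be raised.

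We first extend the $|\mu|^{-1/2}$ estimate to all dimensions, with a weaker norm on $\phi$.

**Theorem 1.1.** There is a neighborhood $V$ of the origin such that for all $\phi$ supported in $V$ and all $(\lambda,\mu)$,

$$|T(\lambda,\mu)|\le C_S|\mu|^{-1/2}\|\nabla\phi\|_{L^1}. \tag{1.4}$$

The phase $x_1^2$ shows that the exponent is optimal. Analyticity cannot be weakened to smoothness and finite type. Indeed, let $S=x_2^3+x_2a(x_1)$, where $a$ is smooth and equals a nonzero constant on each of a sequence of intervals tending to $0$. If $\phi$ is a product bump function supported over one of these intervals and $\mu=(0,-a\lambda)$, then $|T|\approx|\mu|^{-1/3}$.

Our main result replaces $\frac1{n+1}$ by $\frac1{n-1}$.

**Theorem 1.2.** There is a neighborhood $V$ of the origin such that the following hold for $\phi$ supported in $V$, $|\lambda|>2$, and all $\mu$.

**a)** If $\epsilon\le\frac1{n-1}$ and $\epsilon<\frac12$, then

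$$|T(\lambda,\mu)|\le C_S|\lambda|^{-\epsilon}(\ln|\lambda|)^m\|\phi\|_{C^n}. \tag{1.5}$$

**b)** If $n\ge4$ and $\epsilon>\frac1{n-1}$, then $|T(\lambda,\mu)|\le C_S|\lambda|^{-1/(n-1)}\|\phi\|_{C^n}$. If $n=3$ and $\epsilon\ge\frac12$, then $|T(\lambda,\mu)|\le C_S|\lambda|^{-1/2}(\ln|\lambda|)^2\|\phi\|_{C^n}$.

Thus in $\mathbb R^4$ the sharp estimate holds whenever $\epsilon<\frac12$, where [G2] required $\epsilon<\frac14$. One might hope for the range $\epsilon<\frac12$ in every dimension. The next theorem shows that this is false, and that $\frac1{n-1}$ is very nearly the true limit.

**Theorem 1.3.** Let $n\ge4$, and let $k$ be the largest even integer not exceeding $\frac12(n+1)(n-3)$. Let $M>n$ be even, put $N=(n+1)(n-3)M$, and define

$$S(x)=x_1^N+\Big(\sum_{i=2}^n(x_i-x_1^i)^2-x_1^{2M}\Big)^k. \tag{1.6}$$

Then $m=0$ and $\epsilon=\frac1{n+1}+\frac1k+\frac1N$. If $\phi\ge0$ and $\phi(0)>0$, then $\sup_\mu|T(\lambda,\mu)|$ is not $O(|\lambda|^{-\gamma})$ for any $\gamma>\epsilon'$, where

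$$\epsilon'=\frac1{n+1}+\frac1k+\frac1{N+M-n}<\epsilon.$$

Let $\epsilon_n$ be the largest number such that (1.3) holds near the origin for every $S$ in $n$ variables with $\epsilon<\epsilon_n$. Letting $M\to\infty$, we obtain

$$\frac1{n-1}\le\epsilon_n\le\frac1{n+1}+\frac1k=\frac1{n-1}+O(n^{-3})\qquad(n\ge4). \tag{1.7}$$

For $n\ge6$ the upper bound is less than $\frac1{n-2}$, so $n-1$ cannot be replaced by a smaller integer in Theorem 1.2a). We do not determine $\epsilon_n$ exactly. In particular, $n=4$ is the one dimension in which we do not know whether (1.3) holds for all $\epsilon<\frac12$.

### Maximal averages.

Let $\Sigma=\{(x,1+S(x)):x\in B_\rho\}$, and define

$$\mathcal MF(z)=\sup_{s>0}\Big|\int F\big(z-s(x,1+S(x))\big)\phi(x)\,dx\Big|.$$

Iosevich and Sawyer [ISa1], [ISa2] showed that $L^p$ boundedness of such maximal operators forces $\operatorname{dist}(\cdot,H)^{-1/p}$ to be locally integrable on the hypersurface for every hyperplane $H$ not containing the origin. They conjectured that this condition is also sufficient when $p>2$. See [G2] and [IT] for the statement and its history, and [IKeM] for the positive result in $\mathbb R^3$. The conjecture fails in $\mathbb R^{n+1}$ for every $n\ge5$.

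**Theorem 1.4.** Let $n\ge5$, let $S$ be given by (1.6), and let $\rho$ be small. Suppose $\epsilon'<\frac1p<\epsilon$. Then $p>2$, and $\operatorname{dist}(\cdot,H)^{-1/p}$ is integrable on $\Sigma$ for every hyperplane $H$. However, $\mathcal M$ is unbounded on $L^p$ whenever $\phi\ge0$ and $\phi(0)>0$.

For example, one can take $n=5$, $k=M=6$, $N=72$, and $\frac13+\frac1{73}<\frac1p<\frac13+\frac1{72}$. Their other conjecture, which assumes a uniform Fourier decay estimate, is not contradicted.

## 2. Subanalytic Families of Boxes.

We use *definable* to mean globally subanalytic. The restriction of an analytic function to a relatively compact ball in its domain is definable. We need four known facts, of which the first two can be found in [DM].

**(A)** Sets described from definable sets using Boolean operations and quantifiers over real variables are definable. A point can be chosen definably from each nonempty member of a definable family. The members of a definable family of subsets of $\mathbb R$ are unions of boundedly many points and intervals.

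**(B)** Near $\eta=0^+$, a definable function of $\eta$ is continuous and either constant or strictly monotone. Unless it vanishes there, it is asymptotic to $c\eta^r$ with $c\ne0$ and $r\in\mathbb Q$.

**(C)** ([P], [LR]) If $F(\eta,w)$ is bounded and definable on $(0,\eta_0)\times(0,1)^n$, there are an integer $q\ge1$ and an open cube $W$ such that $F(\tau^q,w)$ extends analytically to a neighborhood of $\{0\}\times\overline W$.

**(D)** ([CLR]) The volumes of the members of a definable family of bounded sets form a function definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$. In particular, this function is monotone in any one parameter on boundedly many intervals, uniformly in the other parameters.

The first lemma is the stationary set estimate of Basu, Guo, Zhang and Zorin-Kranich [BGZZ]. They state it for semialgebraic phases, so we repeat their argument.

**Lemma 2.1.** If a set $X\subset B_1$ and a bounded function $p:X\to\mathbb R$ range over a definable family, then

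$$\Big|\int_Xe^{ip}\Big|\le C\sup_s|\{x\in X:s\le p(x)\le s+1\}|.$$

**Proof.** Let $F(s)$ be the measure on the right. By Fubini's theorem, $\int e^{is}F(s)\,ds$ is a fixed nonzero multiple of $\int_Xe^{ip}$. The former integral is bounded by the total variation of $F$, which by (D) is at most $C\sup F$. ∎

Volumes are not definable in our sense, so we introduce a substitute that is. A *box* with sides $\delta_1,\dots,\delta_n$ is a set that, after a permutation of the coordinates, has the form

$$\{x:\ \psi_i(x_1,\dots,x_{i-1})<x_i<\psi_i(x_1,\dots,x_{i-1})+\delta_i,\ \ 1\le i\le n\}.$$

The functions $\psi_i$ are arbitrary. Let $[X]$ be the supremum of $\delta_1\cdots\delta_n$ over the boxes contained in $X$. Containing a box with given sides can be expressed by alternating quantifiers, so $[X]$ depends definably on the parameters of a definable family.

**Lemma 2.2.** If $X\subset[-1,1]^n$ ranges over a definable family, then

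$$[X]\le|X|\le C[X]\,\ln^{n-1}(2+1/[X]).$$

**Proof.** The first inequality is Fubini's theorem. We prove the second by induction on $n$, with $|X|$ in place of $[X]$ inside the logarithm. This is stronger, and for $n=1$ it follows from (A).

Let $l(x')$ be the length of the longest interval in the fiber of $X$ over $x'\in\mathbb R^{n-1}$. By (A), $|X|\le C\int l$. The points with $l\le c|X|$ contribute at most half of this bound. Dyadic pigeonholing gives $\delta$ such that $X'=\{l>\delta\}$ satisfies $\delta|X'|\gtrsim|X|/\ln(2+1/|X|)$. Since $[X]\ge\delta[X']$, the inductive hypothesis applied to $X'$ finishes the proof. ∎

We next put a one-parameter family of boxes into normal form. Below, "analytic" means analytic near $\{0\}\times\overline W$, and $W$ may be shrunk finitely many times. We write $\partial_i=\partial/\partial w_i$ and $w''=(w_1,\dots,w_{n-2})$.

**Lemma 2.3.** Let $X_\eta\subset B_1$ be a definable family with $[X_\eta]\approx\eta^h$ as $\eta\to0$. There are an integer $q\ge1$, an open cube $W$, and an analytic map $\Psi(\tau,w)$ such that $\Psi(\tau,W)\subset X_{\tau^q}$ for small $\tau>0$ and the following hold.

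**a)** After a permutation of the coordinates, the components of $\Psi$ are

$$x_i=\psi_i(\tau,w_1,\dots,w_{i-1})+\tau^{a_i}w_i, \tag{2.1}$$

with integers $0\le a_1\le\dots\le a_n$ whose sum is $qh$.

**b)** For some analytic $A,B,\chi$ one has

$$\psi_n=A(\tau,w'')+\tau^{a_{n-1}}B(\tau,w'')w_{n-1}+\tau^a\chi(\tau,w'',w_{n-1}). \tag{2.2}$$

Either $\chi\equiv0$, or else $a_{n-1}\le a<a_n$ and $\partial_{n-1}^2\chi(0,\cdot)$ has no zeros. We call $\Psi$ *straight* in the first case and *bent* in the second.

**Proof.** Choose definably a box in $X_\eta$ whose sides have product $\approx\eta^h$. Parametrize it by $x_i=\psi_i+\delta_iw_i$ and apply (C). This gives an analytic $\Psi$ whose Jacobian determinant in $w$ has order $qh$ in $\tau$.

Suppose (2.1) has been arranged for the indices below $i$. Let $a_i$ be the least order in $\tau$ among the derivatives $\partial_sx_l$ with $s,l\ge i$. Relabel so that it is attained by $\partial_ix_i$, and shrink $W$ so that $\tau^{-a_i}\partial_ix_i$ has no zeros. Let $\psi_i$ be $x_i$ with $w_i,\dots,w_n$ frozen at the center of $W$. Then $\tau^{-a_i}(x_i-\psi_i)$ is analytic, and we take it as the new coordinate $w_i$.

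This change and all later ones fix $w_1,\dots,w_{i-1}$. Hence the derivatives $\partial_sx_l$ with $s,l\ge i$ remain divisible by $\tau^{a_i}$. It follows that $a_{i+1}\ge a_i$ and that $\partial_{n-1}\psi_n$ is divisible by $\tau^{a_{n-1}}$. The order of the Jacobian determinant is unchanged, so $\sum a_i=qh$.

Finally, let $a$ be the order in $\tau$ of $\partial_{n-1}^2\psi_n$. Taylor's formula in $w_{n-1}$ gives (2.2). If $a\ge a_n$, absorb the last term into $w_n$. Otherwise, shrink $W$ to avoid the zeros of $\partial_{n-1}^2\chi(0,\cdot)$. ∎

The last lemma says that along certain short curves, a combination of $d+1$ functions grows like a polynomial of degree $d$. It rests on the classical factorization of a linear differential operator. A similar count of functions is behind the exponent $\frac1{n+1}$ in [G2].

**Lemma 2.4.** Let $\sigma\ge1$ and $D=\tau\partial_\tau+\sum v_i\partial_i$, where each $\tau^{\sigma-1}v_i$ is analytic. Let $G_0,\dots,G_d$ be analytic. After shrinking $W$, the following holds.

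Fix $W'\Subset W$ and $0<u_0<1\le R$. Let $p(u)$ be the restriction of any linear combination of the $G_i$ to an integral curve of $\tau_0^\sigma D$ that starts at $u=0$ in $\{\tau_0\}\times W'$. If $\tau_0>0$ is small enough, depending on $R$, then

$$\max_{[0,R]}|p|\le C_{d,u_0}R^d\max_{[0,u_0]}|p|.$$

**Proof.** Set $\mathcal L_0=I$ and $\mathcal L_{i+1}=(D-\beta_i)\mathcal L_i$. Here $\beta_i=D(\mathcal L_iG_i)/\mathcal L_iG_i$, or $\beta_i=0$ if $\mathcal L_iG_i\equiv0$. At each step, shrink $W$ so that a nonzero $\mathcal L_iG_i$ is a power of $\tau$ times a nonvanishing analytic function. Then $\beta_i=O(\tau^{1-\sigma})$, and $\mathcal L_{d+1}$ annihilates every $G_i$.

For $0\le u\le R$, the curve satisfies $\tau/\tau_0=1+O(R\tau_0)$, and $w$ changes by $O(R\tau_0)$. If $G$ is the given combination, the restrictions $y_i(u)$ of $\tau_0^{\sigma i}\mathcal L_iG$ satisfy

$$y_i'=y_{i+1}+O(\tau_0)y_i,\qquad y_{d+1}=0.$$

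Hence, as $\tau_0\to0$,

$$p(u)=\sum_{i=0}^d y_i(0)\frac{u^i}{i!}+o(1)\sum_{i=0}^d|y_i(0)|$$

uniformly on $[0,R]$. The conclusion follows from the equivalence of norms on polynomials of degree at most $d$. ∎

## 3. Proof of Theorem 1.1.

The Łojasiewicz gradient inequality [BM] implies that an analytic function $F$ with $F(0)=0$ satisfies $|F|\le C|\nabla F|$ near the origin. Apply this to $S$ and to each of its first derivatives. We obtain $\rho_0<1$ such that $S$ is analytic near $\overline{B_{\rho_0}}$, (1.2) holds for $\rho\le\rho_0$, and

$$|S|+|\nabla S|\le C|\nabla^2S|\quad\text{on }B_{\rho_0}. \tag{3.1}$$

Let $p=\lambda S+\mu\cdot x$. Then

$$|\mu|\le|\nabla p|+|\lambda\nabla S|\le|\nabla p|+C|\nabla^2p|.$$

As $v$ runs over the vectors $e_i$ and $e_i+e_j$, we have $|\nabla p|\approx\max_v|\partial_vp|$ and $|\nabla^2p|\approx\max_v|\partial_v^2p|$. So $B_{\rho_0}$ splits into boundedly many definable pieces, on each of which $|\partial_v^lp|\ge c|\mu|$ for a single $v$ and a single $l\in\{1,2\}$.

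By (A), a line parallel to $v$ meets such a piece in boundedly many intervals, and we may take $\partial_vp$ to be monotone on each. For $|\mu|\ge1$, the van der Corput lemma [St, Ch. 8] bounds the integral over each interval by $C|\mu|^{-1/2}(\sup|\phi|+\int|\partial_v\phi|)$, with both terms taken on the line. Since $\phi$ has compact support, the supremum is at most $\int|\partial_v\phi|$. Integrating over the lines gives (1.4). For $|\mu|<1$, use $\|\phi\|_1\le C\|\nabla\phi\|_1$. ∎

We also need the sublevel set version. For an affine function $\ell$, write $\|\ell\|=|\ell(0)|+|\nabla\ell|$ and

$$E_\rho(\ell,\eta)=\{x\in B_\rho:|S(x)-\ell(x)|\le\eta\}.$$

**Lemma 3.1.** If $\ell\ne0$, then $|E_{\rho_0}(\ell,\eta)|\le C(\eta/\|\ell\|)^{1/2}$.

**Proof.** We may assume $\eta\le c\|\ell\|$. Put $p=S-\ell$. On the set in question, (3.1) gives $\|\ell\|\lesssim\eta+|\nabla p|+|\nabla^2p|$, and the term $\eta$ can be absorbed. Split the set as above. On an interval where $|\partial_v^lp|\gtrsim\|\ell\|$, the points with $|p|\le\eta$ have measure at most $C(\eta/\|\ell\|)^{1/l}$. ∎

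## 4. Proof of Theorem 1.2.

Write $\phi(x)=\int_{y\le x}\partial_{y_1}\cdots\partial_{y_n}\phi(y)\,dy$, where $y\le x$ is meant coordinatewise. Applying Lemma 2.1 on the sets $\{x\in B_\rho:x\ge y\}$, we get, for $\phi$ supported in $B_\rho$,

$$|T(\lambda,\mu)|\le C\|\phi\|_{C^n}\sup_\ell|E_\rho(\ell,1/|\lambda|)|. \tag{4.1}$$

Define

$$\Phi_\rho(\eta)=\sup_\ell\,[E_\rho(\ell,\eta)].$$

By (A) and (B), $\Phi_\rho(\eta)\approx\eta^{h(\rho)}$ with $h(\rho)$ rational. Since $h(\rho)$ takes only countably many values, we can fix $\rho<\rho'<\rho_0$ with $h(\rho)=h(\rho')=h$. We take $V=B_\rho$. Setting $\ell=0$ and using Lemma 2.2 shows that $h\le\epsilon$.

Call a definable family $X_\eta\subset E_\rho(\ell_\eta,\eta)$, with $\ell_\eta$ definable, *extremal* if $[X_\eta]\approx\eta^h$. Such families exist by (A). The proof rests on a dichotomy for the boxes in an extremal family. If they move slowly as $\eta\to0$, then $S$ itself is small on them. If they move quickly, they can be swept out and thickened into a box larger than extremality permits.

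Until the end of the proof of Lemma 4.2, assume $h<\frac12$ and fix an extremal family. Lemma 3.1 gives $\|\ell_\eta\|\lesssim\eta^{1-2h}\to0$. Take $\Psi$ from Lemma 2.3, replacing $q$ by a multiple so that $\ell_{\tau^q}$ is analytic in $\tau$. Put $f_\tau=S-\ell_{\tau^q}$ and $\alpha_i=a_i/q$. Then

$$\alpha_1\le\dots\le\alpha_n,\qquad \sum\alpha_i=h,\qquad f_\tau(\Psi(\tau,w))=\tau^qg(\tau,w), \tag{4.2}$$

with $g$ analytic. Write $g_0=g(0,\cdot)$. We have $a_n>0$, since otherwise $S$ would vanish on the open set $\Psi(0,W)$.

The first lemma measures how much the boxes can be thickened.

**Lemma 4.1.**

**a)** For $w_n$ in any bounded subset of $\mathbb C$, the function $g$ continues analytically when $\tau$ is small. Moreover, $g_0$ is a polynomial in $w_n$ whose degree $\nu$ satisfies $\nu\alpha_n\le1$. (Put $\nu=0$ if $g_0\equiv0$.)

**b)** If $\Psi$ is straight and $a_{n-1}>0$, then $g$ continues in the same way in $(w_{n-1},w_n)$, and $g_0$ is a polynomial in these two variables. Each of its monomials $w_{n-1}^iw_n^l$ satisfies $i\alpha_{n-1}+l\alpha_n\le1$.

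**c)** In all other cases, $2\nu\alpha_{n-1}<1$.

**Proof.** The function $f_\tau\circ\Psi$ depends on $w_n$ only through $\tau^{a_n}w_n$. It therefore continues as claimed. Its Taylor coefficients in $\tau$ of order less than $q$ vanish identically, and the coefficient of $\tau^q$ has degree at most $q/a_n$ in $w_n$. This proves a). In case b), it depends on the last two variables only through $\tau^{a_{n-1}}w_{n-1}$ and $\tau^{a_n}w_n$, and the same argument applies.

For c), we may assume that $\Psi$ is bent, $a_{n-1}>0$, and $\nu\ge1$. We count the zeros of $f_\tau$ on a secant line.

Fix $w''$ and two values $\zeta_1\ne\zeta_2$ of $w_{n-1}$ at which the coefficient of $w_n^\nu$ in $g_0$ is nonzero. Let $\chi^*(\tau,\zeta)$ be affine in $\zeta$ and agree with $\chi(\tau,w'',\zeta)$ at $\zeta_1$ and $\zeta_2$. Define

$$P_\tau(\zeta)=f_\tau\big(\Psi(\tau,w'',\zeta,\tau^{a-a_n}(\chi^*-\chi))\big).$$

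By (2.2), the last two coordinates of the point at which $f_\tau$ is evaluated are

$$\psi_{n-1}+\tau^{a_{n-1}}\zeta\qquad\text{and}\qquad A+\tau^{a_{n-1}}B\zeta+\tau^a\chi^*.$$

These are affine in $\zeta$, with slopes $O(\tau^{a_{n-1}})$. So $P_\tau$ extends to a uniformly bounded holomorphic function on $|\zeta|\le c\tau^{-a_{n-1}}$.

Since $\chi(0,w'',\cdot)$ is strictly convex or strictly concave, the numbers $c_i=\partial_\zeta(\chi^*-\chi)$ at $\tau=0$, $\zeta=\zeta_i$ are nonzero. By a),

$$\tau^{-q}P_\tau(\zeta_i+\tau^{a_n-a}\omega)\longrightarrow g_0(w'',\zeta_i,c_i\omega)\qquad(\tau\to0), \tag{4.3}$$

locally uniformly in $\omega\in\mathbb C$. By Hurwitz's theorem, $P_\tau$ has $\nu$ zeros tending to $\zeta_1$ and $\nu$ zeros tending to $\zeta_2$. Call them $z_1,\dots,z_{2\nu}$. The maximum principle applied to $P_\tau/\prod(\zeta-z_l)$ gives

$$|P_\tau(\zeta)|\le C\tau^{2\nu a_{n-1}}\prod_l|\zeta-z_l|.$$

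Take $\zeta=\zeta_1+\tau^{a_n-a}\omega$, with $\omega$ chosen so that the limit in (4.3) is nonzero. The left side is $\approx\tau^q$, and the product tends to zero. Hence $q>2\nu a_{n-1}$. ∎

**Lemma 4.2.** If also $h\le\frac1{n-1}$, then $S\circ\Psi=O(\tau^q)$.

**Proof.** For $\tau>0$, both $(\tau,w)$ and $(\tau,x)$ are coordinate systems. Let $Z$ be the vector field $\tau\partial_\tau$ taken with $x$ held fixed. In the coordinates $(\tau,w)$, write $Z=\tau\partial_\tau+\sum v_i\partial_i$. The equations $Zx_i=0$ read

$$v_i=-a_iw_i-\tau^{-a_i}\Big(\tau\partial_\tau\psi_i+\sum_{l<i}v_l\partial_l\psi_i\Big).$$

So $v_i$ depends only on $\tau,w_1,\dots,w_i$, and it is analytic apart from a possible pole at $\tau=0$. Let $\sigma\ge0$ be the largest order of these poles.

**Case 1.** $\sigma=0$.

Fix $W'\Subset W$. Following $Z$ changes $w$ at bounded speed and leaves $x$ unchanged. Hence there is $c>0$ such that $\Psi(s\tau,W')\subset\Psi(\tau,W)$ for $1\le s\le1+c$. It follows that

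$$|f_\tau(\Psi(s\tau,w))|\le\tau^q\qquad(1\le s\le1+c,\ w\in W'). \tag{4.4}$$

Fix $w\in W'$ and regard $1,x_1,\dots,x_n,S\circ\Psi$ as analytic germs in one variable $t$, the first argument of $\Psi$. Their span has a basis $G_i(t)$ with distinct orders of vanishing $r_i$. Write

$$S\circ\Psi=\sum b_iG_i(t),\qquad \ell_{\tau^q}\circ\Psi=\sum m_i(\tau)G_i(t).$$

Here $m_i(\tau)\to0$, because $\|\ell_{\tau^q}\|\to0$.

The functions $\tau^{-r_i}G_i(s\tau)$ converge uniformly on $[1,1+c]$ to nonzero multiples of the linearly independent functions $s^{r_i}$. So (4.4) gives $|b_i-m_i(\tau)|\tau^{r_i}\lesssim\tau^q$ for every $i$. Therefore $r_i\ge q$ whenever $b_i\ne0$. This holds for each $w\in W'$, so $S\circ\Psi$ is divisible by $\tau^q$.

**Case 2.** $\sigma\ge1$. We show that this case cannot occur.

Let $j$ be the first index for which $v_j$ has a pole of order $\sigma$. Shrink $W$ so that $\tau^\sigma v_j$ has no zeros. Put

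$$D=\tau\partial_\tau+\sum_{i<j}v_i\partial_i,\qquad d=n-j+2.$$

Comparing $D$ with $Z$ gives

$$Dx_i=0\quad(i<j),\qquad Dx_j=-\tau^{a_j}v_j. \tag{4.5}$$

We will use Lemma 2.4 for the following three lists, and we shrink $W$ accordingly:

$$\{S\circ\Psi,\,1,\,x_j,\dots,x_n\},\qquad\{\partial_n(S\circ\Psi),\,\partial_nx_n\},\qquad\{\partial_{n-1}(S\circ\Psi),\,\partial_{n-1}x_{n-1},\,\partial_{n-1}x_n\}.$$

They have $d+1$, $2$, and $3$ members. Fix cubes $W'\Subset W_1\Subset W$.

Let $K$ be large and put $R=K^{1/d}$. In what follows, constants are independent of $K$, while $\tau_0$ is small depending on $K$. Put $\eta=\tau_0^q$. For $w^0\in W'$, let $(\tau(u),w(u))$, $0\le u\le R$, be the integral curve of $\tau_0^\sigma D$ starting at $(\tau_0,w^0)$. Then $\tau(u)=\tau_0\exp(u\tau_0^\sigma)$ and $w(u)=w^0+O(R\tau_0)$. The coordinates $w_j,\dots,w_n$ are constant along the curve. Define

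$$H(u,w)=f_{\tau_0}(\Psi(\tau(u),w))=\tau(u)^qg(\tau(u),w)+L(u,w), \tag{4.6}$$

where $L(u,w)$ is the affine function $\ell_{\tau(u)^q}-\ell_\eta$ evaluated at $\Psi(\tau(u),w)$. Thus $L$ is affine in $w_n$. If $\Psi$ is straight, it is affine in $(w_{n-1},w_n)$. Statements below about $\partial_{n-1}$ are made and used only in the straight case.

The field $\tau_0^\sigma Z$ is bounded for $\tau\approx\tau_0$ and preserves $x$. So there is a fixed $u_0>0$ such that $\Psi(\tau(u),W_1)\subset\Psi(\tau_0,W)$ for $u\le u_0$. Consequently $H$ and $L$ are $O(\eta)$ on $[0,u_0]\times W_1$. Since $L$ is affine in the relevant variables, the same is true of $\partial_nL$ and $\partial_{n-1}L$. By (4.6), it is then true of $\partial_nH$ and $\partial_{n-1}H$.

By (4.5), the coordinates $x_1,\dots,x_{j-1}$ are constant along each curve. Therefore the restrictions of $H$, $\partial_nH$ and $\partial_{n-1}H$ to the curve are linear combinations of the first, second and third lists, respectively. Lemma 2.4 and (4.6) now give

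$$|L|\le CR^d\eta,\qquad|\partial_nL|\le CR\eta,\qquad|\partial_{n-1}L|\le CR^2\eta \tag{4.7}$$

at the points $(u,w(u))$, for $0\le u\le R$.

We next thicken the swept-out set by displacements $\xi$ of one of the following kinds.

* If $j=n$, take $\xi=0$ and put $b=0$.
* If $j\le n-1$, we may take $\xi=(0,\dots,0,\xi_n)$ with $0\le\xi_n\le K^b$, for any $b\in[0,\frac12]$ with $\nu b\le1$.
* If $j\le n-2$ and Lemma 4.1b) applies, we may instead take $\xi=(0,\dots,0,\xi_{n-1},\xi_n)$ with $0\le\xi_i\le K^{\alpha_i}$. In this case put $b=\alpha_{n-1}+\alpha_n$.

For each kind, Lemma 4.1 gives $|g(\tau(u),w(u)+\xi)|\le CK$ when $\tau_0$ is small. We also have $R|\xi_n|+R^2|\xi_{n-1}|\le2K$. This is because $d\ge3$ for the second kind, while $d\ge4$ and $\alpha_i<\frac12$ for the third. By (4.6) and (4.7),

$$|H(u,w(u)+\xi)|\le CK\eta.$$

The displacement moves $x$ by $o(1)$ as $\tau_0\to0$. Hence all the points $\Psi(\tau(u),w(u)+\xi)$ lie in $E_{\rho'}(\ell_\eta,CK\eta)$.

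These points contain a box, which we describe one coordinate at a time.

* For $i<j$, the coordinate $x_i$ does not depend on $u$. Varying $w_i^0$ moves it over an interval of length $\gtrsim\tau_0^{a_i}$.
* Once these coordinates are fixed, fix $w_j^0$ and vary $u$. By (4.5), $x_j$ moves monotonically over an interval of length $\gtrsim R\tau_0^{a_j}$.
* Once $u$ is fixed as well, use (2.1) for $i>j$. Varying $w_i^0$ gives an interval of length $\gtrsim\tau_0^{a_i}$. In a thickened direction we vary $\xi_i$ instead, and these directions contribute a total extra factor $K^b$.

It follows that $\Phi_{\rho'}(CK\eta)\ge cK^{1/d+b}\eta^h$. On the other hand, $\Phi_{\rho'}(CK\eta)\le C'K^h\eta^h$. Since $K$ is arbitrary,

$$h\ge\frac1d+b. \tag{4.8}$$

It remains to check that (4.8) contradicts the assumptions on $h$.

If $j=n$, it says $h\ge\frac12$.

If $j=n-1$, take $b=\alpha_n\ge h/n$. Then (4.8) gives $h\ge\frac n{3(n-1)}$. This number is at least $\frac12$ for $n\le3$, and it exceeds $\frac1{n-1}$ for $n\ge4$.

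Suppose $j\le n-2$. If Lemma 4.1b) applies, take $b=\alpha_{n-1}+\alpha_n\ge\frac{2h}n>\frac{2h}{n+1}$. Otherwise take $b=\min(\frac1\nu,\frac12)$. Since $h<\frac12$, (4.8) forces $b=\frac1\nu$. Parts a) and c) of Lemma 4.1 then give

$$h\le(n-1)\alpha_{n-1}+\alpha_n<\frac{n+1}{2\nu},$$

so again $b>\frac{2h}{n+1}$. Because $d\le n+1$, in both situations (4.8) yields $h>\frac{1+2h}{n+1}$. This means $h>\frac1{n-1}$, a contradiction. ∎

**Proof of Theorem 1.2.**

Suppose $h<\frac12$ and $h\le\frac1{n-1}$. By Lemma 4.2, $|S|\le C\eta$ on a set of measure $\approx\eta^h$. Comparing with (1.2) gives $h\ge\epsilon$, and so $h=\epsilon$.

Under the hypotheses of b), it follows that $h>\frac1{n-1}$ when $n\ge4$, and $h\ge\frac12$ when $n=3$. Part b) is then a consequence of Lemma 2.2 and (4.1).

Under the hypotheses of a), the inequality $h\le\epsilon$ puts us in the situation above, so $h=\epsilon$. It remains to obtain the correct power of the logarithm. Write $E=E_\rho(\ell,\eta)$. We claim that for some rational $\theta>0$,

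$$\big[E\cap\{|S|\ge K\eta\}\big]\le C\eta^\epsilon K^{-\theta}\qquad(K\ge1,\ 0<\eta<1), \tag{4.9}$$

uniformly in $\ell$.

Let $\Gamma(K)$ be the supremum over $\ell$ and $\eta$ of the left side divided by $\eta^\epsilon$. It is bounded, nonincreasing and definable. Suppose it does not tend to zero. Then we can definably choose $\ell(K)$ and $\eta(K)$ for which the quotient stays bounded below. Since the set is nonempty, $\eta(K)\le C/K$. By (B) we may use $\eta$ as the parameter. This produces an extremal family on which $|S|/\eta\to\infty$ uniformly, contrary to Lemma 4.2. So $\Gamma(K)\to0$, and (B) gives (4.9).

By resolution of singularities [AGV], $B_\rho$ is covered up to a null set by finitely many injective maps $\pi:(0,1]^n\to B_{\rho_0}$, analytic near the closed cube, such that

$$|S\circ\pi(t)|\approx t^\beta,\qquad|\det D\pi(t)|\approx\frac{t^\kappa}{t_1\cdots t_n}.$$

Here $\beta_i\ge0$ and $\kappa_i\ge1$ are integers. By (1.2), $\kappa_i\ge\epsilon\beta_i$ for all $i$, with equality for at most $m+1$ indices. For $t\in(0,1]^n$, put

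$$Y=\{s\in[\tfrac12,1]^n:\pi(s_1t_1,\dots,s_nt_n)\in E\},\qquad K=\frac{ct^\beta}\eta,\qquad\Delta=t^{\kappa-\epsilon\beta}.$$

We choose $c$ so that $|S|\ge K\eta$ on the part of $E$ corresponding to $Y$. That part has measure $\approx t^\kappa|Y|$, and we must sum these measures over dyadic $t$.

The terms with $K<1$ contribute at most $C|\{x\in B_\rho:|S|\le C\eta\}|\lesssim\eta^\epsilon|\ln\eta|^m$. For $K\ge1$, Lemma 2.2 and (4.9) give

$$t^\kappa[Y]\le t^\kappa|Y|\lesssim\eta^\epsilon K^{-\theta}|\ln\eta|^{n-1}.$$

The supremum of $t^\kappa[Y]K^\theta\eta^{-\epsilon}$ over $\ell$ and over $t$ with $K\ge1$ is a definable function of $\eta$. By (B), a definable function of at most logarithmic growth is bounded. Since $t^\kappa\approx\Delta(K\eta)^\epsilon$, we conclude that

$$[Y]\lesssim\Delta^{-1}K^{-\epsilon-\theta}.$$

Lemma 2.2 also gives $|Y|\lesssim[Y]^{1-\gamma}$ with $\gamma=\frac\theta{2(\epsilon+\theta)}$. Therefore

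$$t^\kappa|Y|\lesssim\eta^\epsilon\Delta^\gamma K^{-\theta/2}.$$

Now sum over dyadic $t$ with $K\ge1$, beginning with the coordinates for which $\kappa_i=\epsilon\beta_i$. Each of these has $O(|\ln\eta|)$ possible values, and the sum in one of them is geometric because of $K^{-\theta/2}$. Together they contribute $O(|\ln\eta|^m)$. The sum in the remaining coordinates is geometric because of $\Delta^\gamma$. Thus $|E|\lesssim\eta^\epsilon|\ln\eta|^m$ uniformly in $\ell$, and (4.1) gives (1.5). ∎

## 5. Proofs of Theorems 1.3 and 1.4.

The example combines two effects. Along the moment curve, an affine function can match $x_1^N$ up to an error of order $n+1$. Transversally to that curve, the second term of (1.6) vanishes on a sphere that collapses at the origin, which is the mechanism in Varchenko's example [V].

**Proof of Theorem 1.3.**

Put $y_i=x_i-x_1^i$ for $2\le i\le n$. The map $x\mapsto(x_1,y)$ preserves measure, and

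$$S=x_1^N+(|y|^2-x_1^{2M})^k$$

is a sum of two nonnegative terms. For fixed $x_1$ and $\delta>0$,

$$\big|\{y\in\mathbb R^{n-1}:\big||y|^2-x_1^{2M}\big|\le\delta\}\big|\approx\delta\,(x_1^{2M}+\delta)^{(n-3)/2}. \tag{5.1}$$

Take $\delta=r^{1/k}$ and integrate over $|x_1|\le r^{1/N}$. Since $N\ge2Mk$, we have $\delta\le r^{2M/N}$. Hence

$$|\{S\le r\}|\approx r^{\frac1k+\frac{1+(n-3)M}N}=r^{\frac1k+\frac1{n+1}+\frac1N}.$$

This identifies $\epsilon$ and shows that $m=0$.

For small $t>0$, the Taylor polynomial of degree $n$ of $x_1^N$ at $x_1=t$ is $\sum_{i=0}^nc_it^{N-i}x_1^i$, with $c_i$ independent of $t$. Define

$$\ell_t(x)=c_0t^N+\sum_{i=1}^nc_it^{N-i}x_i,\qquad\eta=t^{N+M-n}.$$

Let $X_t$ be the set on which

$$|x_1-t|\le t(\eta t^{-N})^{1/(n+1)}\qquad\text{and}\qquad\big||y|^2-x_1^{2M}\big|\le\eta^{1/k}.$$

Because $M>n$, on $X_t$ we have $x_1\approx t$, $\eta^{1/k}\le t^{2M}$, and $|y|\lesssim t^M$. Now write

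$$S-\ell_t=\Big(x_1^N-\sum_{i=0}^nc_it^{N-i}x_1^i\Big)+(|y|^2-x_1^{2M})^k-\sum_{i=2}^nc_it^{N-i}y_i.$$

On $X_t$, the first term is $O(t^{N-n-1}|x_1-t|^{n+1})=O(\eta)$. The second is at most $\eta$, and the third is $O(t^{N-n+M})=O(\eta)$. By (5.1) and the identity $(n-3)M=\frac N{n+1}$,

$$|X_t|\approx t(\eta t^{-N})^{\frac1{n+1}}\,\eta^{\frac1k}\,t^{(n-3)M}=t\,\eta^{\frac1{n+1}+\frac1k}=\eta^{\epsilon'}.$$

The sets $X_t$ shrink to the origin, so

$$\int_{\{|S-\ell_t|\le C\eta\}}\phi\,dx\gtrsim\eta^{\epsilon'}. \tag{5.2}$$

Suppose $|T(\lambda,\mu)|\le C|\lambda|^{-\gamma}$ for all $\lambda$ and $\mu$, with $\gamma>\epsilon'$. Since $\epsilon'<1$ and $T$ is bounded, we may assume $\gamma<1$. Let $\psi\ge0$ be a Schwartz function that is at least $1$ on $[-C,C]$. By Fourier inversion, the left side of (5.2) is at most

$$\int\psi\Big(\frac{S-\ell_t}\eta\Big)\phi\,dx\lesssim\int|\hat\psi(s)|\,\Big|T\Big(\frac s\eta,-\frac{s\nabla\ell_t}\eta\Big)\Big|\,ds\lesssim\eta^\gamma.$$

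This contradicts (5.2) as $t\to0$. ∎

**Proof of Theorem 1.4.**

For $n\ge5$ we have $\epsilon<\frac12$, so $p>2$. Take $\rho\le\rho_0$.

If $H$ is vertical, the distance to $H$ is the absolute value of a nonconstant affine function of $x$, and the integrability is clear. Otherwise $H$ is the graph of $1+\ell$ for an affine $\ell$, and the distance is comparable to $|S-\ell|$. For $\ell\ne0$, the integrability follows from Lemma 3.1 and $\frac1p<\frac12$. For $\ell=0$, it follows from (1.2) and $\frac1p<\epsilon$.

To see that $\mathcal M$ is unbounded, we test it on slabs, as in the proof of the necessary condition. With $\ell_t$ and $\eta$ as above, put

$$\Lambda(z)=z_{n+1}-\nabla\ell_t\cdot(z_1,\dots,z_n).$$

Choose a nonnegative $F\in C_c^\infty$ that equals $1$ on $\{|z|\le10,\ |\Lambda(z)|\le2C\eta\}$ and satisfies $\|F\|_p\lesssim\eta^{1/p}$.

Let $z$ lie within distance $\frac12$ of $(0,\dots,0,1)$, and take $s=\Lambda(z)/(1+\ell_t(0))$. For small $t$ we have $0<s<2$, and

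$$\Lambda\big(z-s(x,1+S(x))\big)=-s\,\big(S(x)-\ell_t(x)\big).$$

By (5.2), $\mathcal MF(z)\gtrsim\eta^{\epsilon'}$ for all such $z$. Hence $\|\mathcal MF\|_p/\|F\|_p\gtrsim\eta^{\epsilon'-1/p}$, which tends to infinity as $t\to0$. ∎

## 6. References.

[AGV] V. Arnold, S. Gusein-Zade, A. Varchenko, *Singularities of differentiable maps*, Vol. II, Birkhäuser, 1988.

[BGZZ] S. Basu, S. Guo, R. Zhang, P. Zorin-Kranich, *A stationary set method for estimating oscillatory integrals*, J. Eur. Math. Soc. **28** (2026), 2067–2100.

[BM] E. Bierstone, P. Milman, *Semianalytic and subanalytic sets*, Publ. Math. IHÉS **67** (1988), 5–42.

[BNW] J. Bruna, A. Nagel, S. Wainger, *Convex hypersurfaces and Fourier transforms*, Ann. of Math. **127** (1988), 333–365.

[CLR] G. Comte, J.-M. Lion, J.-P. Rolin, *Nature log-analytique du volume des sous-analytiques*, Illinois J. Math. **44** (2000), 884–888.

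[D] J. J. Duistermaat, *Oscillatory integrals, Lagrange immersions and unfolding of singularities*, Comm. Pure Appl. Math. **27** (1974), 207–281.

[DM] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. **84** (1996), 497–540.

[G1] M. Greenblatt, *Estimates for Fourier transforms of surface measures in $\mathbb R^3$ and PDE applications*, arXiv:1302.4070.

[G2] M. Greenblatt, *Fourier transforms of indicator functions, lattice point discrepancy, and the stability of integrals*, arXiv:1810.10507.

[IKeM] I. Ikromov, M. Kempe, D. Müller, *Estimates for maximal functions associated with hypersurfaces in $\mathbb R^3$ and related problems of harmonic analysis*, Acta Math. **204** (2010), 151–271.

[IM] I. Ikromov, D. Müller, *Uniform estimates for the Fourier transform of surface carried measures in $\mathbb R^3$ and an application to Fourier restriction*, J. Fourier Anal. Appl. **17** (2011), 1292–1332.

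[ISa1] A. Iosevich, E. Sawyer, *Maximal averages over surfaces*, Adv. Math. **132** (1997), 46–119.

[ISa2] A. Iosevich, E. Sawyer, *Oscillatory integrals and maximal averages over homogeneous surfaces*, Duke Math. J. **82** (1996), 103–141.

[IT] I. Ikromov, G. Toshpulatov, *Sharp estimates for the Fourier transform of surface-carried measures and maximal operators associated with hypersurfaces in $\mathbb R^4$ with vanishing Gaussian curvature*, arXiv:2602.18163.

[K] V. N. Karpushkin, *A theorem concerning uniform estimates of oscillatory integrals when the phase is a function of two variables*, J. Soviet Math. **35** (1986), 2809–2826.

[LR] J.-M. Lion, J.-P. Rolin, *Théorème de préparation pour les fonctions logarithmico-exponentielles*, Ann. Inst. Fourier **47** (1997), 859–884.

[P] W. Pawłucki, *Le théorème de Puiseux pour une application sous-analytique*, Bull. Polish Acad. Sci. Math. **32** (1984), 555–560.

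[St] E. M. Stein, *Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals*, Princeton University Press, 1993.

[V] A. N. Varchenko, *Newton polyhedra and estimates of oscillatory integrals*, Funct. Anal. Appl. **10** (1976), 175–196.
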